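\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Eu}{\mathsf E}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
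\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\val}{val}

\title{Cusp and Cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a very general cubic fourfold of discriminant $2p$, where
$p\ge37$ is a prime congruent to $1$ modulo $3$. Let $S$ be the K3 surface
whose derived category is the Kuznetsov component of $X$. We prove that
$[X]-[S]-3$ has infinite order in the Grothendieck ring of varieties modulo
$\LL-1$. Thus the Bondal--Larsen--Lunts measure is not injective even
rationally, and the equivalence of categories does not lift to an
$\LL$-equivalence. The obstruction takes values in the Picard group of a
modular curve and is built from quantum cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $K_0(\Var)$ be the Grothendieck ring of complex varieties, and let $\LL$
be the class of the affine line. Let $K_0(\mathrm{Cat})$ be the Grothendieck
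ring of pretriangulated dg categories, with relations given by
semiorthogonal decompositions. Bondal, Larsen and Lunts \cite{BLL}
constructed a homomorphism
\begin{equation}\label{BLL}
 K_0(\Var)/(\LL-1)\longrightarrow K_0(\mathrm{Cat})
\end{equation}
that sends a smooth projective variety to its bounded derived category.

A smooth cubic fourfold $X$ has a decomposition
$D^b(X)=\langle\mathcal A_X,\cO,\cO(1),\cO(2)\rangle$ \cite{Kuz}. Fix a prime
$p\equiv1\pmod3$. The divisor of cubics of discriminant $2p$ is birational to
the moduli space of polarized K3 surfaces of degree $2p$ \cite{Has}. If $X$ is
general in this divisor and $S$ is the associated surface, then
$\mathcal A_X\simeq D^b(S)$ \cite{AT}. So $[X]-[S]-3$ lies in the kernel
of~\eqref{BLL}.

\begin{theorem}\label{Main}
Let $p\ge37$ be a prime with $p\equiv1\pmod3$. Let $X$ be a very general
cubic fourfold of discriminant $2p$, and let $S$ be its associated K3
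surface. Then $[X]-[S]-3$ has infinite order in $K_0(\Var)/(\LL-1)$.
\end{theorem}

\begin{corollary}\label{Cor}
The homomorphism \eqref{BLL} is not injective after tensoring with $\Q$.
Moreover, for $X$ and $S$ as above and every $f\in\Z[\LL]$ with $f(1)\ne0$,
\[
 f(\LL)\cdot\bigl([X]-\LL[S]-1-\LL^2-\LL^4\bigr)\ne0\quad\text{in }K_0(\Var).
\]
\end{corollary}

Kuznetsov and Shinder \cite{KS} proposed that equivalences of derived
categories should give relations in $K_0(\Var)[\LL^{-1}]$.
Corollary~\ref{Cor} shows that this fails for Kuznetsov components of cubic
fourfolds, even if one also inverts all positive integers and the classes of
all projective spaces. The first case is discriminant $74$. Counterexamples
for abelian varieties \cite{Ef,IMOU} and hyperk\"ahler manifolds \cite{Mei}
were found by comparing integral Hodge structures, whereas the transcendental
Hodge structures of $X$ and $S$ agree up to a Tate twist.

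The closest work concerns rationality. Katzarkov, Kontsevich, Pantev and Yu
\cite{KKPY} proved that a very general cubic fourfold is irrational. The
preprint \cite{OAI} treats very general cubics of every sufficiently large
admissible discriminant, with an ineffective threshold. We use neither result,
and we do not prove that the cubics in Theorem~\ref{Main} are irrational. We do
borrow from \cite{KKPY} the idea of splitting the quantum connection by
eigenvalues over a non-archimedean base, and of following the pieces through
the decomposition theorems of Iritani \cite{Ir} and Iritani--Koto \cite{IK}.

We let $X$ and $S$ move over a curve. The quantum cohomology of a K3 surface
is classical, but that of a K3 fibration contains a modular form of weight
six. This form remembers the Fricke curve $M=X_0^+(p)$, and the fibration sits
at its cusp. Any smooth projective variety determines finitely many points of
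$M$ in the same way. These points depend on the quantum parameters, but the
reduction of their sum in $\Pic M$ does not. For a cubic fibration the sum is
either zero or the elliptic point of order three. By a theorem of Mazur,
neither differs from the cusp by torsion. The picture agrees with mirror
symmetry, where $M$ is the K\"ahler moduli space of $S$ \cite{Dol} and the cubic
corresponds to a Gepner point \cite{Toda}.

\subsection*{Notation and conventions}
Varieties are over $\C$ unless stated otherwise. We write $H(Y)$ for the even
cohomology with complex coefficients. All Gromov--Witten invariants have genus
zero. The field $\K$ is the completed algebraic closure of $\C((x))$, with
valuation $\val$ and residue field $\C$.

\begin{center}
\begin{tabular}{@{}ll@{}}
\toprule
\textbf{Symbol}&\textbf{Meaning}\\
\midrule
$V_\lambda$, $\theta$, $\Omega$&The data attached to an eigenvalue (Section~\ref{Conic}).\\
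$J_1$, $J_2$&Its differential invariants \eqref{J}.\\
$\mu_\Phi$&The measure attached to a plane curve $\Phi$ (Section~\ref{Drift}).\\
$\Phi_c$&Plane models of $X_0^+(p)$ (Section~\ref{Anchor}).\\
$\infty$, $P$&The cusp and the elliptic point of order $3$ of $X_0^+(p)$.\\
\bottomrule
\end{tabular}
\end{center}

\section{Thick Conic}\label{Conic}

The periods of a K3 fibration trace out a first-order deformation of a plane
conic. In this section we explain how to recognize such a deformation inside
an arbitrary quantum connection, and we attach two scalar invariants to it.

Let $\fL\supset\C$ be an algebraically closed field with finitely many
commuting, linearly independent $\C$-derivations $\partial_a$. By a
\emph{derivation} of $\fL$ we mean an $\fL$-linear combination of these. A
\emph{$z$-connection} is a free $\fL[[z]]$-module $\cH$ of finite rank with
commuting covariant derivatives
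$\nabla_a,\nabla_{z\partial_z}:\cH\to z^{-1}\cH$. Its \emph{eigenvalues} are
those of $-z\nabla_{z\partial_z}$ on $\cH/z\cH$. By the splitting lemma, the
generalized eigenspaces lift to a decomposition $\cH=\bigoplus\cH_\lambda$.

For $\lambda\in\fL$, consider the commuting operators
\[
 \theta=\nabla_{z\partial_z}+\frac\lambda z+\frac32,\qquad
 \nabla^\lambda_a=\nabla_a-\frac{\partial_a\lambda}z .
\]
The Levelt--Turrittin theorem gives
$\cH[z^{-1}]=\ker\theta^k\oplus\operatorname{im}\theta^k$ for $k\gg0$. We
denote the first summand by $V_\lambda$ and the projection onto it by $\pr$.
The formation of $V_\lambda$ is exact and commutes with extensions of $\fL$.
The projection factors through $\cH_\lambda[z^{-1}]$, and
$\dim V_\lambda\le\operatorname{rk}\cH_\lambda$. The operators
$\nabla_a^\lambda$ define a flat connection on $V_\lambda$. We write
$\partial v$ for $\nabla_\partial^\lambda v$.

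Put $R=\fL[\eps]/(\eps^2)$, and suppose that the following conditions hold.
\begin{enumerate}
\item[(a)] $V_\lambda$ is a free $R$-module of rank $3$, with $\eps$ acting
as $\theta$.
\item[(b)] $\pr(\cH)$ is a line $\fL\Omega$.
\item[(c)] For some derivation $\partial$, the vectors
$\Omega,\partial\Omega,\partial^2\Omega$ form an $R$-basis, and every
$\partial_a\Omega$ lies in $R\Omega+R\,\partial\Omega$.
\end{enumerate}
Then $\partial^3\Omega+p_1\partial^2\Omega+p_2\partial\Omega+p_3\Omega=0$ for
some $p_i\in R$. We use the classical Laguerre--Forsyth invariants of this
equation \cite{Wil}, with primes denoting $\partial$:
\[
 \Pi=p_2-p_1'-\frac{p_1^2}3,\qquad
 \Theta=p_3-\frac{p_1p_2}3+\frac{2p_1^3}{27}-\frac{p_1''}3-\frac{\Pi'}2 .
\]
They do not change when $\Omega$ is multiplied by a unit. If
$\partial=g\delta$ for a unit $g$, then
\begin{equation}\label{covariance}
 \Pi^\partial=g^2\Pi^\delta+2\Bigl(\frac{g''}g-\frac{3g'^2}{2g^2}\Bigr),
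 \qquad \Theta^\partial=g^3\Theta^\delta .
\end{equation}
The equation with solutions proportional to $1,t,t^2$ has $\Theta=0$ and
$\Pi=2\{t;\partial\}$, where $\{t;\partial\}$ is the Schwarzian derivative.

Let $\Pi_0\in\fL$ be the reduction of $\Pi$ modulo $\eps$. If
$\Theta=\eps\vartheta$ with $\vartheta\in\fL^*$, we put
\begin{equation}\label{J}
 \kappa=\frac{\Pi_0}2-\frac{\vartheta''}{3\vartheta}
        +\frac{7\vartheta'^2}{18\vartheta^2},\qquad
 J_1=\frac{\kappa^3}{\vartheta^2},\qquad
 J_2=\frac{\kappa'}\vartheta-\frac{2\kappa\vartheta'}{3\vartheta^2}.
\end{equation}
By \eqref{covariance}, $\kappa$ transforms as a quadratic differential, and
$J_1,J_2$ transform as functions. If $J_1'\ne0$, then
\begin{equation}\label{recover}
 \kappa=J_1r^2,\qquad \vartheta=J_1r^3,\qquad\text{where }
 r=\frac{J_1'}{3J_1J_2}.
\end{equation}
So $J_1$ and $J_2$ determine both $\vartheta$ and $\Pi_0$.

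\begin{definition}
Let $\Phi\subset\mathbb A^2_\C$ be an irreducible curve with smooth projectivemodel $M$. An eigenvalue $\lambda$ has \emph{type $\Phi$} if (a)--(c) hold,
$\Theta\in\eps\fL^*$, the function $J_1$ is not constant, and
$(J_1,J_2)\in\Phi(\fL)$. Its \emph{position} is the corresponding point of
$M(\fL)$.
\end{definition}

An eigenvalue has at most one type, because $J_1$ is transcendental over $\C$.

\begin{lemma}\label{intrinsic}
The type and the position do not depend on $\partial$. Suppose, moreover, that
an element $t$ of an extension of $\fL$ satisfies $dt\ne0$,
$dt\wedge dJ_1=0$ and $\Pi_0=2\{t;\partial\}$. Then the ratios of the
coordinates of $\Omega$ in a flat basis of $V_\lambda/\eps V_\lambda$ are
rational functions of $t$ with constant coefficients.
\end{lemma}

\begin{proof}
Extend $\fL$ so that $V_\lambda$ has a flat $R$-basis. After reordering the
basis and rescaling $\Omega$, we have $\Omega=(1,T,U)$ with $\partial T$ a
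unit. Condition (c) says that $dU=U_1\,dT$. Since $d^2=0$, we get
$dU_k=U_{k+1}\,dT$ for all $k$. With respect to
$\delta=(\partial T)^{-1}\partial$, the equation of $\Omega$ is
$\delta^3\Omega=(U_3/U_2)\,\delta^2\Omega$. Hence $\Pi^\delta$,
$\Theta^\delta$ and all their $\delta$-derivatives are rational expressions in
the $U_k$, and they do not depend on $\partial$. The first assertion follows
from~\eqref{covariance}.

Now reduce modulo $\eps$. The triples $(1,T,U)$ and $(1,t,t^2)$ satisfy
projectively equivalent equations with respect to $\delta$. All their
$\delta$-derivatives have differentials proportional to $dT$. So in the field
generated by these derivatives, every element killed by $\delta$ is constant.
The second assertion follows.
\end{proof}

In particular, types and positions are preserved by isomorphisms, extensions
of $\fL$, changes of coordinates, and pullback along submersions.

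\section{Drifting Points}\label{Drift}

We now apply Section~\ref{Conic} to quantum cohomology. Fix $\Phi$ and $M$ as
above. The result of this section is a motivic measure.

\begin{theorem}\label{Measure}
There is a group homomorphism
$\mu_\Phi:K_0(\Var)/(\LL-1)\to\Pic M$ whose value on a connected smooth
projective variety is given by Definition~\ref{mu}.
\end{theorem}

\begin{notation}
Let $Y$ be connected, smooth and projective. Choose a homogeneous basis $T_a$
of $H(Y)$ that is integral in degree two, with $T_0=1$, and put
$d_a=\frac12\deg T_a$. We use a Novikov variable $Q_a$ and the derivation
$\partial_a=Q_a\partial/\partial Q_a$ when $d_a=1$. Otherwise we use a linear
coordinate $t_a$ and $\partial_a=\partial/\partial t_a$. The big quantum
connection on $H(Y)[[z]]$ is
\[
 \nabla_a=\partial_a+\frac{T_a\star}z,\qquad
 \nabla_{z\partial_z}=z\partial_z-\frac{\Eu\star}z+\frac{\deg-\dim Y}2,
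\]
where $\Eu=c_1(Y)+\sum(1-d_a)t_aT_a$. Let $\fM_Y$ be the field generated over
$\C$ by the variables, the structure constants of $\star$, and their
derivatives. We regard the quantum connection as a $z$-connection over
$\overline{\fM}_Y$.
\end{notation}

The positions of the eigenvalues of type $\Phi$ form a Galois-invariant divisor
on $M$. Its class is a point $D_Y\in(\Pic M)(\fM_Y)$.

A \emph{box} is a $\K$-affinoid that is a product of closed annuli in the $Q_a$
and closed discs about $0$ in the $t_a$, subject to the following condition.
There is an $s\in\mathbb R$ such that, at every point of the box,
\begin{itemize}
\item the class $\sum\val(Q_a)T_a-s\,c_1(Y)$ is positive on
$\overline{NE}(Y)\setminus\{0\}$;
\item $\val(t_a)\ge-s(d_a-1)$ whenever $d_a\ge2$.
\end{itemize}
The coefficient of $Q^\beta$ in a structure constant is a polynomial in the
$t_a$ with $d_a\ge2$. If $t_a$ is given weight $d_a-1$, this polynomial has
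weight $c_1(Y)\cdot\beta$ plus a constant. So the structure constants converge
on every box, and $\fM_Y$ embeds in $\Frac A$, where $A$ is the affinoid
algebra of the box.

\begin{lemma}\label{constant}
For every box, $D_Y$ extends to a morphism $\Spec A\to\Pic M$. The reduction in
$(\Pic M)(\C)$ of its value at a $\K$-point depends neither on the point nor on
the box.
\end{lemma}

\begin{proof}
The ring $A$ is regular, so the extension exists by Weil's theorem
\cite[Section~8.4]{BLR}. An analytic map from a closed disc or annulus to an
abelian variety defined over $\C$ extends to some semistable formal model of
the source. The special fiber of this model is a connected union of rational
curves, so the map has constant reduction; compare \cite{Ch}. Changing one
coordinate at a time, we obtain constancy on a box. Finally, the allowed
values of $\val(Q)$ form an open convex set. Hence any two boxes are joined by
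a chain of overlapping boxes.
\end{proof}

\begin{definition}\label{mu}
We denote this reduction by $\mu_\Phi(Y)\in\Pic M$.
\end{definition}

\begin{lemma}\label{decomp}
Let $\widetilde Y$ and $(Y_1,\dots,Y_r)$ be one of the following:
\begin{enumerate}
\item the blow-up of $Y$ along a smooth connected $Z$ of codimension $r\ge2$,
and $(Y,Z,\dots,Z)$;
\item the projectivization of a rank $r\ge2$ bundle on $Y$, and
$(Y,\dots,Y)$.
\end{enumerate}
Then there are $\K$-points $\tilde b$ and $b_j$ in boxes for $\widetilde Y$ and
$Y_j$ with the following property. The formal neighborhood of $\tilde b$ is
isomorphic to the product of the formal neighborhoods of the $b_j$, and the
quantum connection of $\widetilde Y$ there is isomorphic to the direct sum of
those of the~$Y_j$.
\end{lemma}

\begin{proof}
Theorem~1.1 of \cite{Ir} and Theorem~1.7 of \cite{IK} give an invertible formal
change of variables and an isomorphism of connections. Both are defined over
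the graded completion $\C[\mathfrak q^{\pm1/e}][[Q,\tilde\tau]][[z]]$. Here
$e$ is a positive integer, $Q$ is the Novikov variable of $Y$, $\mathfrak q$
corresponds to a line in a fiber of $\widetilde Y\to Y$, and
$\tilde\tau\in H^*(\widetilde Y)$. A Novikov monomial of $\widetilde Y$ or
$Y_j$ is sent to the monomial of the image class in $Y$, times a power of
$\mathfrak q$.

Restrict to even classes. Choose an integral ample class $\omega$ on $Y$ and
substitute $\mathfrak q^{1/e}=1$ and $Q^\beta=x^{\omega\cdot\beta}$. This gives
isomorphisms over $\C[[x,\tilde\tau,z]]$, which we extend to
$\K[[\tilde\tau,z]]$. Let $\tilde b$ be the point $\tilde\tau=0$, and let $b_j$
be its images. The divisor equation absorbs degree-two components into units
of $\C[[x]]$ that multiply the Novikov variables. So at each of these points
$\val(Q)$ is the pullback of $\omega$, and $t_a\in\C[[x]]$. Thus $b_j$ lies in a
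box with $s=0$. At $\tilde b$ all the $t_a$ vanish, and $c_1(\widetilde Y)$ is
ample over $Y$. Thus $\tilde b$ lies in a box with $s$ small and negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Measure}]
In Lemma~\ref{decomp}, different summands have no common eigenvalue. Indeed,
the derivative along the unit of $H(Y_j)$ equals $1$ on the eigenvalues of the
$j$th summand and $0$ on the others. By Lemma~\ref{intrinsic},
$D_{\widetilde Y}=\sum D_{Y_j}$ over the fraction field of the formal
neighborhood. Since $\Pic M$ is separated, the equality also holds at the
closed point. Hence $\mu_\Phi(\widetilde Y)=\sum\mu_\Phi(Y_j)$.

For a blow-up with exceptional divisor $E$, the two cases together give
$\mu_\Phi(\widetilde Y)-\mu_\Phi(E)=\mu_\Phi(Y)-\mu_\Phi(Z)$. These relations
present $K_0(\Var)$ \cite{Bit}. The equality
$\mu_\Phi(Y\times\PP^1)=2\mu_\Phi(Y)$ shows that $\mu_\Phi$ kills the ideal
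$(\LL-1)$.
\end{proof}

\begin{lemma}\label{finite}
For a given $y\in K_0(\Var)$, we have $\mu_\Phi(y)=0$ for all but finitely many
$\Phi$. The measure $\mu_\Phi$ vanishes on all curves.
\end{lemma}

\begin{proof}
The class $y$ is a combination of finitely many smooth projective varieties,
and each has finitely many eigenvalues. An eigenvalue can have a type only if
$\dim H(Y)\ge6$.
\end{proof}

\section{Modular Anchor}\label{Anchor}

In this section we choose the curve $\Phi$ and compute the measure of a K3
fibration. Let $p$ be as in Theorem~\ref{Main}. Let $\Gamma$ be generated by
$\Gamma_0(p)$ and the Fricke involution, and let $M=X_0^+(p)$ be the
compactification of $\Gamma\backslash\HH$. The primes congruent to $1$ modulo
$3$ for which $M$ is rational are $7,13,19,31$ \cite{Ogg}. So our $M$ has
positive genus.

\begin{notation}\label{family}
Let $C$ be a very general complete intersection curve in the Baily--Borel
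compactification of the moduli space of K3 surfaces of degree $2p$. It misses
the boundary. It meets the discriminant transversally, at polarized surfaces
with one node and no automorphisms. Choose a cover $B\to C$ of positive genus
that is \'etale over these points and carries a family $\cS\to B$ with a
polarization $h$. Then $\cS$ is a smooth projective threefold. After any finite
base change, the monodromy-invariant part of $H^2$ of a general fiber is
spanned by $h$. Indeed, the primitive Hodge structure of a very general fiber
is irreducible, and the period map is not constant.
\end{notation}

Rational curves on $\cS$ lie in the fibers. Let $F=\sum_{d>0}N_dq^d$, where
$N_d$ is the Gromov--Witten invariant of fiber classes of $h$-degree $d$. Put
\[
 G=\Bigl(q\frac d{dq}\Bigr)^5F,\qquad q=e^{2\pi it}.
\]
The modularity of such fifth derivatives was first observed in string theory;
see \cite{HM}.

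\begin{lemma}\label{modular}
The series $G$ is the expansion of a meromorphic modular form of weight $6$ for
$\Gamma$. This form has a pole in $\HH$.
\end{lemma}

\begin{proof}
Divide the Noether--Lefschetz series of $\cS\to B$ by $\eta^{24}$. The result
is a weakly holomorphic form of weight $-3/2$ for the Weil representation of
$\langle2p\rangle$. Let $c(D,r)$ be its coefficient of exponent $D/4p$ in the
component $r\in\Z/2p$. Then $c(D,r)=c(D,-r)$, and $c(D,r)=0$ for $D<-4p$. The
Gromov--Witten/Noether--Lefschetz correspondence and the Yau--Zaslow formula
give
\[
 N_d=\sum_{k\mid d}k^{-3}\,c(d^2/k^2,\,d/k).
\]
These facts are proved in \cite{MP,KMPS}; see also \cite{OW} for fibrations
with nodal fibers.

Next we use the regularized theta lift from weight $3/2-k$ to weight $2k$
\cite{Zem,ABS}, with $k=3$ and trivial twist. Its Fourier expansion says that
$\sum d^5N_dq^d$ is a nonzero constant multiple of
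\[
 \sum_{D<0,\ r}c(D,r)\,|D|^{5/2}\sum(pAt^2+Bt+C)^{-3}.
\]
The inner sum is over integers $A>0$, $B$, $C$ with $B^2-4pAC=D$ and
$B\equiv r\pmod{2p}$. This is a meromorphic form of weight $6$ for
$\Gamma_0(p)$. The Fricke involution replaces $r$ by $-r$, so it preserves the
form.

Only one term has a pole at the root of $pt^2+t+1$, because the higher
multiples of this polynomial have $D<-4p$. Its coefficient $c(1-4p,1)$ is the
intersection number of the base curve with the divisor of K3 surfaces that
have an isotropic divisor class of degree one. This number is positive, since
the base covers an ample complete intersection.
\end{proof}

For $c\in\C^*$, substitute $\Pi_0=0$, $\vartheta=cG$ and $\partial=q\,d/dq$ in
\eqref{J}. By \eqref{covariance}, the resulting $J_1,J_2$ are rational
functions on $M$. Let $\Phi_c$ be the closure of the image of $(J_1,J_2)$.

\begin{lemma}\label{birational}
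The function $J_1$ is not constant, and $M\dashrightarrow\Phi_c$ is birational.
A given plane curve equals $\Phi_c$ for only finitely many $c$.
\end{lemma}

\begin{proof}
If $G$ vanishes to order $j\ge1$ at $q=0$, then $\kappa$ tends to $j^2/18$. So
$J_1$ has a pole at the cusp.

Suppose that $(J_1,J_2)$ takes the same general value at $t_1,t_2\in\HH$. Then
it is preserved by a local isomorphism $\varphi$ with $\varphi(t_1)=t_2$. By
\eqref{recover}, $\varphi$ is a M\"obius transformation that preserves
$G\,dt^3$. The poles of $G$ accumulate at every real point, so $\varphi$
preserves $\HH$. The group of all such $\varphi$ contains $\Gamma$, and it is
discrete because it preserves the set of poles. But $\Gamma$ is a maximal
discrete subgroup of $PSL_2(\mathbb R)$ \cite{Hel}. Hence $\varphi\in\Gamma$.

Replacing $c$ by $sc$ multiplies $(J_1,J_2)$ by $(s^{-2},s^{-1})$. A curve
preserved by infinitely many of these scalings is rational, and $M$ is not.
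\end{proof}

Let $B'\to B$ be a connected cover of degree $m$ whose ramification indices
over the nodal fibers are all even. The singularities of $\cS\times_BB'$ have
the form $u_1u_2+u_3^2=u^{2w}$. Resolve each of them by blowing up the singular
point $w$ times, and call the result $Y$. Let $a>0$ be the sum of $2g(B')-2$
and the degree of the Hodge line bundle on $B'$.

\begin{theorem}\label{AnchorTheorem}
If $c=m/(6pa)$, then $\mu_{\Phi_c}(Y)=[\infty]$.
\end{theorem}

We first compute the Gromov--Witten invariants of $Y$. Deform the cover by
replacing $u^{2w}$ locally with $\prod_{k=1}^w(u-\alpha_k)^2$. Blowing up the
sections $\{u_1=u_2=u_3=0,\ u=\alpha_k\}$ in turn gives a smooth projective
deformation of $Y$. So for this computation we may assume that every $w$
equals $1$.

Let $E_i\simeq\PP^1\times\PP^1$ be the exceptional divisors, and let $f$ be the
class of a fiber. By Notation~\ref{family}, the classes $h,f,E_i$ form a basis
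of $H^2(Y)$. In particular, the two rulings of $E_i$ have the same class
$\ell_i$. We have $c_1(Y)=-af-\sum E_i$ and an orthogonal decomposition
\[
 H(Y)=H_0\oplus\bigoplus_{i\ge1}H_i,\qquad
 H_0=\langle1,h,f,h^\vee,f^\vee,\pt\rangle,\qquad
 H_i=\langle E_i,\ell_i\rangle,
\]
where $h^\vee,f^\vee$ are dual to $h,f$. Let $q$ be the Novikov variable
measuring $h$-degree. Put $q_i=Q^{\ell_i}$, and let $\tau_i$ be the linear
coordinate along $\ell_i$.

\begin{lemma}\label{potential}
The quantum part of the potential of $Y$ is $mF(q)+\sum_iF_i$, where $F_i$ is a
power series in $q_i\tau_i$ that begins with $-2q_i\tau_i$.
\end{lemma}

\begin{proof}
We follow the argument of Li and Ruan \cite{LR}. Apply the degeneration formula
\cite{Li} to the degeneration of $Y$ to the normal cone of $E=\sum E_i$.
Consider a connected relative map to $(Y,E)$ with $n$ ordinary markings and $l$
contact points of total order $k>0$. Its class lies in a fiber and has
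$c_1=-k$, so its virtual dimension is $n+l-2k<n$. Insertions of positive degree
therefore give zero.

Hence a contributing curve lies entirely on one side and has no contact points.
On the side of $Y$, its class is orthogonal to $f$ and to all $E_i$, and the
virtual dimension without markings is zero. Let $R_d$ be this contribution in
degree $d$. On the side of the $i$th bubble, the class is a multiple of
$\ell_i$. Only insertions from $H_i$ matter there, because the other classes of
positive degree restrict to zero on $E_i$. The dimension constraint makes this
contribution a series $F_i$ in $q_i\tau_i$. Each of the two rulings is an
unobstructed family that sweeps out $E_i$ once, and $E_i\cdot\ell_i=-1$. This
gives the first term of $F_i$.

Next, deform the cover so that it is unramified over the nodal fibers. The
pullback of $\cS$ is now smooth. Its Noether--Lefschetz numbers are $m$ times
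those of $\cS$, so its invariants are $mN_d$. It has a semistable degeneration
to the union of $Y$ with quadric threefolds attached along the $E_i$. The same
dimension count shows that $R_d=mN_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{AnchorTheorem}]
By Lemma~\ref{potential}, $\nabla_{z\partial_z}$ is block triangular for the
order
\[
 1;\qquad h,f;\qquad h^\vee,f^\vee;\qquad H_1,H_2,\dots;\qquad\pt,
\]
with no entries between different $H_i$, $i\ge1$. The six basis vectors of
$H_0$ contribute the eigenvalue $t_0$. Let $K_i$ be the diagonal block of
$\Eu\star{}-t_0$ on $H_i$. Its nonzero eigenvalues are functions of
$(q_i,\tau_i)$, and they are not constant by homogeneity. So
$\dim V_\lambda\le2$ for $\lambda\ne t_0$. From now on $\lambda=t_0$.

\smallskip
\noindent\textit{The exceptional blocks.}
At $\tau_i=0$ the trace of $K_i$ is $-4q_i$. So $0$ is at most a simple
eigenvalue of $K_i$. If it occurs, its eigenvector is non-isotropic, since
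$K_i$ is self-adjoint. The grading operator is skew, so $\theta$ acts on the
corresponding summand as $z\partial_z+\frac32+O(z)$. In either case the diagonal
block of $\theta$ on $H_i((z))$ is bijective, and its inverse preserves every
$z^kH_i[[z]]$.

\smallskip
\noindent\textit{The main block.}
Let $T$ be a basis vector of $H_0$, of degree $2d$. The diagonal entry of
$\theta$ on $z^kT$ is $k+d$. By exactness, the six vectors $[T]=\pr(z^{-d}T)$
form a basis of $V_\lambda$. Let $\Lambda$ be the $\fL[[z]]$-lattice spanned by
the vectors $z^{1-d}T$ and by the spaces $z^{-1}H_i$, $i\ge1$. It is preserved
by the off-diagonal entries of $\theta$ and by the inverses of the diagonal
blocks. Thus $\Lambda\subset\theta\Lambda$, and so $\pr(\Lambda)=0$.

It follows that $\pr(\cH)$ is spanned by $\Omega=[1]$, and that
\[
 \eps[T]=a[fT],\qquad \partial[T]=[h\star T]\quad\text{for }
 \partial=q\,\partial/\partial q .
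\]
The derivation along $f$ acts as $\eps/a$. The remaining coordinate derivations
kill every $[T]$. Put $y=\int_Yh^3+m\,\partial^3F$. Since $h^2f=2p$, we get
\begin{align*}
 \partial\Omega&=[h],&\partial^2\Omega&=y[h^\vee]+2p[f^\vee],&
 \partial^3\Omega&=y'[h^\vee]+y[\pt],\\
 \eps\Omega&=a[f],&\eps\,\partial\Omega&=2pa[h^\vee],&
 \eps\,\partial^2\Omega&=2pa[\pt].
\end{align*}
Conditions (a)--(c) hold, and
\[
 \partial^3\Omega=\frac\eps{2pa}\bigl(y\,\partial^2\Omega+y'\,\partial\Omega\bigr).
\]
Therefore $\Pi=0$ and $\Theta=\eps y''/(6pa)=\eps cG$. So $\lambda$ has type
$\Phi_c$, and its position is the expansion $\Spec\C((q))\to M$ at the cusp. On
every box $\val(q)>0$, because $c_1(Y)$ vanishes on a general fiber. Hence the
position reduces to $\infty$.
\end{proof}

\section{Third Turn}\label{Turn}

We do not compute the quantum cohomology of a cubic fibration. The monodromy of
order three in the quantum connection of a fiber will be enough to locate it
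on $M$. The curve $X_0(p)$ has two elliptic points of order three, which the
Fricke involution interchanges. Let $P\in M$ be their image. All other elliptic
points of $M$ have order two.

Let $B'$ be a curve of positive genus, and let $\cX'\to B'$ be a smooth
projective fivefold whose generic fiber is a smooth cubic in $\PP^5$. Assume
that, after any finite base change, the monodromy-invariant cohomology of a
general fiber $X$ is
\[
 I=\langle1,h,h^2,h^3,h^4,\sigma\rangle .
\]
Here $h$ is the hyperplane class and $\sigma$ is a nonzero primitive algebraic
class. Let $\Sigma\subset B'$ be a nonempty finite set outside of which the
family consists of smooth cubics.

\begin{theorem}\label{TurnTheorem}
There is a finite set $\mathcal E$ of plane curves with the following property.
Let $B''\to B'$ be a connected cyclic cover of degree $7$, \'etale over
$\Sigma$, and put $\cX=\cX'\times_{B'}B''$. If $\Phi_c\notin\mathcal E$, then
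$\mu_{\Phi_c}(\cX)$ equals $0$ or $[P]$.
\end{theorem}

Let $\iota:X\hookrightarrow\cX$ be a general fiber. Rational curves on $\cX$ lie
in fibers, and in genus zero the virtual class of $\cX$ restricts to that of
$X$. So an invariant of $\cX$ with an insertion $\iota_*\gamma$ equals the
corresponding invariant of $X$. It follows that the filtration
\[
 W_1=\iota_*I\ \subset\ W_2=\ker\iota^*\ \subset\ H(\cX)
\]
is preserved by the quantum connection. Both $W_1$ and $H(\cX)/W_2$ are
pullbacks along $\iota^*$ of the quantum connection of $X$ on $I$, with
$\nabla_{z\partial_z}$ shifted by $\frac12$ and $-\frac12$, respectively. We
call their eigenvalues \emph{horizontal}, and we write $V_\lambda(I)$ for
$V_\lambda(H(\cX)/W_2)$. Then
\begin{equation}\label{dims}
 \dim V_\lambda=2\dim V_\lambda(I)+\dim V_\lambda(W_2/W_1).
\end{equation}

\begin{lemma}\label{vertical}
The types of the non-horizontal eigenvalues lie in a finite set $\mathcal E$
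that does not depend on $B''$. If a horizontal eigenvalue $\lambda$ has a type,
then $\dim V_\lambda(I)=3$.
\end{lemma}

\begin{proof}
For a point $b\in B''$ over $\Sigma$, let $U_b$ be the preimage of a small disc
about $b$. A cubic fourfold has no odd cohomology. So the Leray spectral
sequence shows that $W_2$ is spanned by the images of the spaces
$H_c^{\mathrm{ev}}(U_b)$. Since $W_1=W_2^\perp$, we obtain
\[
 W_2/W_1=\bigoplus_bH_b,
\]
where $H_b$ is the quotient of $H_c^{\mathrm{ev}}(U_b)$ by the radical of its
intersection form. For the same reason, the image $I_b$ of
$H(\cX)\to H(U_b)$ is the full preimage of $I$ under $H(U_b)\to H(X)$.

An invariant with an insertion supported in $U_b$ involves only stable maps to
$U_b$. So the sum above is a direct sum of connections, and $H_b$ is pulled
back from a connection with parameter space $I_b$. This connection depends only
on $U_b$ and $I$, hence only on the image of $b$ in $\Sigma$. Let $\mathcal E$
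be the set of types occurring in these finitely many connections.

If $\lambda$ is not horizontal, then $\cH_\lambda$ is the direct sum of the
$\lambda$-summands of the $H_b$. Conditions (b) and (c) force $V_\lambda$ to
come from a single summand. So its type lies in $\mathcal E$.

Now let $\lambda$ be horizontal. Extend a generator of the deck group to an
automorphism of $\overline{\fM}_{\cX}$. It permutes the horizontal eigenvalues,
of which there are at most six. Its $720$th power fixes them all and still
permutes the seven points over each point of $\Sigma$ transitively. So
$\dim V_\lambda(W_2/W_1)$ is divisible by $7$. If $\dim V_\lambda=6$, then
\eqref{dims} gives $\dim V_\lambda(I)=3$.
\end{proof}

For the rest of the section, $q$ is the Novikov variable of a line on $X$, and
$\mathbf t$ denotes the other five coordinates on $I$. Put
$D=\nabla^\lambda_{q\partial_q}$.

\begin{lemma}\label{thirds}
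At most one eigenvalue $\lambda$ satisfies $\dim V_\lambda(I)=3$. For this
$\lambda$, the space $V_\lambda(I)$ has a basis $v_0,v_{1/3},v_{2/3}$, defined
over $\C(q)[[\mathbf t]]$, such that
\[
 \theta v_\nu=0,\qquad\nabla^\lambda_{\mathbf t}v_\nu=0,\qquad Dv_\nu=\nu v_\nu .
\]
\end{lemma}

\begin{proof}
At $\mathbf t=0$ we have $\Eu=3h$, $h^{\star5}=27q\,h^{\star2}$ and
$h\star\sigma=0$ \cite{Bea}. So $\Eu\star$ has three simple nonzero
eigenvalues, and the eigenvalue $0$ with multiplicity three. Let $\mathcal I$
be the rank three summand over $\C(q)[[\mathbf t,z]]$ that deforms the latter.
If $\dim V_\lambda(I)=3$, then $\lambda$ is the only eigenvalue of
$\mathcal I$. This proves uniqueness. It also shows that
$\lambda\in\C(q)[[\mathbf t]]$ and that $\lambda$ vanishes at $\mathbf t=0$.

We first construct the basis at $\mathbf t=0$. Take $v_0=\sigma/z$. The summand
spanned by the powers of $h$ is generated by $1$, with the relation \cite{Giv}
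\[
 D^5\cdot1=3\xi\,(3D+1)(3D+2)\cdot1,\qquad \xi=q/z^3 .
\]
Homogeneity gives $\theta\cdot1=-(3D+1)\cdot1$. For $\nu=\frac13,\frac23$, the
scalar equation has a nonzero formal solution in $\xi^{-\nu}\C[[\xi^{-1}]]$. By
Poincar\'e duality it gives a section killed by $D$ and $\theta$. Since $3\nu$
is an integer, this section has the form $q^{-\nu}v_\nu$ with
$v_\nu\in I\otimes\C(q)((z))$. The three vectors $v_\nu$ are independent,
because the numbers $\nu$ are distinct modulo $\Z$.

The equality $\dim V_\lambda(I)=3$ means that $\theta$ is regular singular,
with integer exponents, on $\mathcal I[z^{-1}]$ over the generic point of the
$\mathbf t$-space. We use the formal version of Deligne's regularity theorem
\cite[Theorem~4.1.4]{Ked}: a flat connection over $k[[\mathbf t,z]][z^{-1}]$
that is regular at the generic point of $z=0$ is induced from a
finite-dimensional $k$-vector space, on which $\nabla_{\mathbf t}$ vanishes
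and $\nabla_{z\partial_z}$ acts linearly. Take $k=\C(q)$. Then the elements of
$\mathcal I[z^{-1}]$ killed by $\nabla^\lambda_{\mathbf t}$ and by a power of
$\theta$ form a three-dimensional $\C(q)$-vector space that spans
$V_\lambda(I)$. Restriction to $\mathbf t=0$ identifies this space with the span
of the $v_\nu$, compatibly with $D$ and $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TurnTheorem}]
If no eigenvalue has type $\Phi_c$, the measure is zero. Otherwise,
Lemmas~\ref{vertical} and~\ref{thirds} show that there is exactly one such
eigenvalue $\lambda$. Then $\lambda$, $V_\lambda$, $\Omega$ and the position
$\mathsf x$ are defined over $\fM_{\cX}$.

Choose a box, with algebra $A$. Since $M$ embeds in $\Pic M$,
Lemma~\ref{constant} shows that $\mathsf x$ maps the box into the residue disc
of a single point $\bar{\mathsf x}\in M(\C)$, and
$\mu_{\Phi_c}(\cX)=[\bar{\mathsf x}]$. Suppose that $\bar{\mathsf x}\ne P$.

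Let $A_0$ be the algebra of the product of the annuli in the box. Let $\fF$ be
the fraction field of the ring of formal power series over $\Frac A_0$ in the
remaining coordinates. It contains both $A$ and $\C(q)[[\mathbf t]]$, and its
field of constants is $\K$.

Let $w\in\C(M)$ be a uniformizer at $\bar{\mathsf x}$. The element
$w(\mathsf x)\in A$ has norm less than one, so we may substitute it into any
series in $\C[[w]]$. There is a M\"obius transform $\zeta$ of the coordinate on
$\HH$ with the following property. If $\bar{\mathsf x}$ is an ordinary point,
an elliptic point of order two, or the cusp, then $\zeta$, $\zeta^2$, or
$e^\zeta$, respectively, is a uniformizer of $\C[[w]]$. Pull $\zeta$ back by
$\mathsf x$, working in a Picard--Vessiot extension of $\fF$. The field
$\fF(\zeta)$ is then either of degree at most two or purely transcendental over
$\fF$. In particular, it contains no cubic extension of $\fF$.

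By \eqref{recover}, the invariant $\Pi_0$ of $\lambda$ is pulled back from $M$,
so it equals $2\{\zeta;\partial\}$. By Lemma~\ref{intrinsic}, the ratios of the
flat coordinates of $\Omega$ modulo $\eps$ lie in $\K(\zeta)$.

On the other hand, $V_\lambda(I)$ is a three-dimensional quotient of
$V_\lambda$ killed by $\theta$, so it equals $V_\lambda/\eps V_\lambda$. Write
the image of $\Omega$ as $\sum a_\nu v_\nu$ with $a_\nu\in\fF$. Every $a_\nu$ is
nonzero by condition (c). The vectors $q^{-\nu}v_\nu$ form a flat basis, and so
\[
 q^{1/3}a_{1/3}/a_0\in\K(\zeta).
\]
Therefore $q$ is a cube in $\fF$, hence in $\Frac A_0$, hence in $A_0$. A unit
of $A_0$ has the form $\gamma\,Q^\beta(1+g)$ with $\gamma\in\K^*$ and $|g|<1$.
So the class of a line must be divisible by $3$ in $H_2(\cX,\Z)$ modulo
torsion. This is impossible, because a line has degree one against the closure
of a hyperplane section of the generic fiber.
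\end{proof}

\section{Final Tally}

It remains to compare the two fibrations. Their special fibers are not under
control. We remove them by changing the genus of the base, which changes the
scale $c$ of the measure but not the fibers.

\begin{lemma}\label{Mazur}
The class $[P]-[\infty]$ has infinite order in $\Pic M$.
\end{lemma}

\begin{proof}
Both points are rational on the standard model of $X_0^+(p)$ over $\Q$. Their
difference is nonzero because $M$ has positive genus. The group of rational
points of the Jacobian of $X_0^+(p)$ is torsion-free \cite[Theorem~3]{Maz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $k_0\subset\C$ be a countable algebraically closed field over which the two
moduli spaces and Hassett's birational map are defined. We prove the theorem
for every pair $(X,S)$ that is generic over $k_0$. Suppose that
\begin{equation}\label{relation}
 N\bigl([X]-[S]-3\bigr)\in(\LL-1)K_0(\Var)
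\end{equation}
for some $N>0$.

\smallskip
\noindent\textit{Spreading out.}
The geometric generic point of the curve $C$ of Notation~\ref{family} is also
generic over $k_0$. So some isomorphism $\C\simeq\overline{\C(C)}$ over $k_0$
carries $(X,S)$ to the pair over that point. A relation in the Grothendieck
ring involves finitely many varieties and morphisms. Hence \eqref{relation}
holds in the Grothendieck ring of varieties over $B'\setminus\Sigma$, for some
finite cover $B'\to B$ and some finite set $\Sigma\subset B'$.

Enlarging $B'$ and $\Sigma$, we may assume that the ramification over the nodal
fibers is even, that $\Sigma$ contains the points over these fibers, and that
the cubics form a smooth family over $B'\setminus\Sigma$. Let $Y'\to B'$ be the
threefold of Section~\ref{Anchor}. Let $\cX'\to B'$ be a smooth projective
completion of the cubic family. The transcendental Hodge structure of a very
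general fiber is irreducible and not constant, so $\cX'$ satisfies the
assumption of Section~\ref{Turn}.

\smallskip
\noindent\textit{Choosing the scale.}
Let $B''\to B'$ be a cyclic cover of degree $7$ branched away from $\Sigma$.
Let $Y$ and $\cX$ be the pullbacks of $Y'$ and $\cX'$. As the number of branch
points grows, the number $c=m/(6pa)$ attached to $B''\to B$ takes infinitely
many values. By Lemmas~\ref{finite} and~\ref{birational}, we can choose $B''$
so that $\Phi_c\notin\mathcal E$ and so that $\mu=\mu_{\Phi_c}$ vanishes on the
fibers of $Y'$ and $\cX'$ over $\Sigma$.

\smallskip
\noindent\textit{The contradiction.}
Pull the relation back to $B''$, pass to total spaces, and apply $\mu$. The
fibers over $\Sigma$ contribute nothing, and neither does the class of the base
curve. Therefore
\[
 N\bigl(\mu(\cX)-\mu(Y)\bigr)=0 .
\]
By Theorems~\ref{AnchorTheorem} and~\ref{TurnTheorem}, the class in parentheses
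is $-[\infty]$ or $[P]-[\infty]$. The first has nonzero degree, and the second
has infinite order by Lemma~\ref{Mazur}. This proves Theorem~\ref{Main}.
Corollary~\ref{Cor} follows by reducing modulo $\LL-1$.
\end{proof}

\end{document}
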